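\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\nt}{\medskip\noindent}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cO}{{\cal O}}
\newcommand{\PP}{{\bf P}}
\newcommand{\CC}{{\bf C}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\begin{center}
{\bf An Application of a Bochner Identity\\
to Powers of the Ideal of a Flag Variety}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\nt {\bf 0. Introduction.}
Let $Y\subsetneq\PP^n$ be a smooth nondegenerate complex variety of codimension $r$, cut out scheme-theoretically by quadrics. Let $\cI_Y$ be its ideal sheaf, $I\subset S=\CC[x_0,\dots,x_n]$ its homogeneous ideal, and $\fm\subset S$ the irrelevant ideal. We will compare two integers:

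\medskip

$e_Y$, the least $e$ for which
$$H^i(\PP^n,\cI_Y^k(p))=0\quad\mbox{whenever } i>0,\ k\ge0,\ p\ge e+2(k-1),$$

and the secant defect $\df(Y)=2\dim Y+1-\dim\operatorname{Sec}(Y)$.

\medskip

The vanishing theorem of \cite{BEL} gives $e_Y\le 2r-n$, which is usually about as large as $n$. Bertram, who introduced $e_Y$, used log canonical divisors made of minors and Pfaffians to replace this by a constant in three cases.

\nt {\bf Theorem 1:} (\cite{Be}, \S3) One has $e_Y\le-1$ for a Segre product of two projective spaces, $e_Y\le0$ for a quadratic Veronese variety, and $e_Y\le-3$ for a Grassmannian of lines.

\medskip

He asked whether $e_Y\le1$ holds for all Veronese embeddings. We prove that it holds for all rational homogeneous varieties, with no positivity hypothesis on the embedding.

\nt {\bf Theorem 2:} Let $Y=G/P\subsetneq\PP^n$ be embedded by the complete linear series of any ample line bundle. Then for all $k\ge1$ and $t\ge0$,
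$$H^t_\fm(S/I^k)_p=0\quad\mbox{if}\quad p\ge2k-t\quad\mbox{and}\quad p\ge k+\min(t,k-1).$$
In particular $H^i(\PP^n,\cI_Y^k(p))=0$ for $i>0$ and $p\ge2k-1$, so $e_Y\le1$.

\medskip

A general flag variety comes with no matrix whose minors could be used. We work instead with the Lie superalgebra $\fn$ that is Koszul dual to $A=S/I$. The modules $I^k/I^{k+1}$ are controlled by the cohomology of $\fn$ with coefficients in symmetric powers of $\fn^*$, together with the differential forms on the cone over $Y$. A Bochner identity takes care of the first, and a Casimir operator takes care of the second.

We set up notation in \S1. In \S2 we reduce Theorem 2 to two vanishing statements, which are proved in \S3 and \S4. A lemma on homogeneous bundles is left to an appendix. For $Y$ as in Theorem 2, we obtain in \S2 and \S5:

\medskip

(i) $I^k=I^{(k)}\cap\fm^{2k}$ for all $k$. That is, a form of degree at least $2k$ lies in $I^k$ as soon as it vanishes to order $k$ along $Y$.

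\medskip

(ii) $I^k$ has a linear resolution for $k\ge2\dim Y+2$.

\medskip

(iii) The Rees algebra $\bigoplus_k I^k$ has rational singularities, so it is normal and Cohen--Macaulay.

\medskip

(iv) $e_Y=1-\df(Y)$, except possibly for the adjoint varieties of types $B,D,E,F,G$. In particular $e_Y=1$ whenever the secant variety has dimension $2\dim Y+1$, so the bound in Theorem 2 is optimal.

\nt {\bf Remarks:} The case $k=2$, $t=1$ of Theorem 2 is the vanishing that Wahl proved for Veronese varieties and asked about for $G/P$ (\cite{W}, Theorem 2.1 and Problem 2.7). For $2\times2$ minors of a generic matrix, (i) is in \cite{DEP}, and the Cohen--Macaulay property in (iii) is in \cite{Br}. For arbitrary smooth $Y$ cut out by quadrics, \cite{EHL} gives the equality of $I^k$ and $I^{(k)}$ from degree $2k+2n$ on. Raicu \cite{Ra} and Perlman \cite{Pe} determined which powers of generic determinantal and Pfaffian ideals have linear resolutions. For $\PP^l\times\PP^l$ with $l\ge2$ the condition is $k\ge l$. So the threshold in (ii) has the right order of growth, though we do not claim that it is sharp.

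For the adjoint varieties excluded in (iv) we prove only that $e_Y$ is $0$ or $1$. These are the only flag varieties whose $e_Y$ is left undetermined.

The Koszul dual of $A$ is studied in \cite{GKR}, and is related to a Borcherds superalgebra in \cite{CP}. Lemma 3.2 is a form of Kostant's Laplacian formula \cite{Ko} for it. The use of different metrics on the exterior and symmetric factors in \S3 is taken from Fishel, Grojnowski and Teleman \cite{FGT} and Slofstra \cite{Sl}, who treat loop and Kac--Moody algebras. The surjectivity in Proposition 4.1 is a case of Kumar's theorem on Gaussian maps \cite{Ku}.

\bigskip

\nt {\bf \S1. Casimir Operators and Koszul Duality:}
Let $G$ be semisimple and simply connected, and write $V_\nu$ for the irreducible module of highest weight $\nu$. Then $Y$ is the orbit of the highest weight line $\CC v\subset V_\lambda$ for some $\lambda$. If a factor $G_2$ of $G$ acts through a five-dimensional quadric, we replace it by ${\rm Spin}_7$. Put $V=V_\lambda^*$, so that $S=\Sym V$ and $A_q=V_{q\lambda}^*$. Let $U$ be the cone $\operatorname{Spec}A$ with its vertex removed.

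\nt {\bf Definitions:} (a) On a graded $G$-module, $N$ is multiplication by $q$ in degree $q$. With dual bases $u_a,u^a$ of $\mathfrak g$ for the Killing form, write
$$\sum\xi_a\ot\xi^a=|\lambda|^2\,N\ot N-\sum u_a\ot u^a.$$
The action of this symmetric tensor on a product $M\ot M'$ is denoted by $\Theta$.

(b) The operator $C$ acts on a copy of $V_\nu$ in degree $q$ by the scalar $\frac12(|q\lambda+\rho|^2-|\nu+\rho|^2)$, where $\rho$ is half the sum of the positive roots.

(c) A graded module $M$ is {\bf bounded} if, for each $q$, the weights of $M_q$ have length at most $q|\lambda|$. It is {\bf small} if their length is always less than $q|\lambda|$.

\medskip

For instance $V^{\ot q}$ is bounded, and is the sum of one copy of $A_q$ and a small module. All our inner products will be Hermitian and invariant under a compact form of $G$, with distinct degrees orthogonal. Thus $\Theta$ and $C$ are self-adjoint.

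\nt {\bf Lemma 1.1:} (a) On $M\ot M'$ we have $C=C\ot1+1\ot C+\Theta$.

(b) $C=0$ on $A$, and $\sum(\xi_af)(\xi^ag)=0$ for $f,g\in A$. On the small summand of $V^{\ot q}$ we have $C>0$.

(c) If $M$ and $M'$ are bounded and live in positive degrees, then $\Theta\ge0$. If one of them is small, then $\Theta>0$.

\medskip

{\bf Proof:} Part (a) is the formula for the Casimir operator on a tensor product, and it gives the identity in (b). Among the constituents of a product of irreducible modules, the Casimir operator is largest exactly on the Cartan product. This proves the rest of (b). It also shows that the least eigenvalue of $\Theta$ on $V_\nu\ot V_{\nu'}$, in degrees $q$ and $q'$, is $qq'|\lambda|^2-(\nu,\nu')$. Now (c) follows from Cauchy--Schwarz.

\medskip

We will use the following known facts.

\medskip

(1) The algebra $A$ is Koszul (\cite{IM}, \cite{Bz}), so $I$ is generated by quadrics. The quadratic dual of $A$ is the enveloping algebra of a graded Lie superalgebra $\fn=\bigoplus_{m\ge1}\fn_m$, generated by $\fn_1=V^*$, in which $\fn_m$ has the parity of $m$. Let $\fc=\bigoplus\fc_m$ be its graded dual. The Chevalley--Eilenberg complex $\Lambda\fc$ is a free dg algebra resolution of $A$. Thus $H^b(\fn,\CC)=A_b$, in internal degree $b$ (see \cite{GKR}).

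Here and below, $\Lambda$ and $S^j$ of a superspace are taken in the super sense. We have $\fc_1=V$ and $\fc_2=I_2$. For $m\ge2$, the module $\fc_m$ embeds in $I_2\ot V^{\ot(m-2)}$. So it is small, and $C>0$ on it.

\medskip

(2) Let $M$ be a nonnegatively graded $\fn$-module on which $\fn_m$ lowers degrees by $m$. Filtering $M$ by degree shows that $\Lambda\fc\ot M\to A\ot M$ is a quasi-isomorphism. We regard $A\ot M$ as a complex of free $A$-modules, with $A\ot M_m$ in cohomological degree $-m$. Then
$$H^b(\fn,M)_q=H^{b-q}(A\ot M)_q.$$

(3) In characteristic zero, cotangent complexes may be computed from dg algebra resolutions (\cite{Q}, \S9). So up to shifts, $A\ot\fc$ is the cotangent complex of $A$ over $\CC$, and $A\ot\bar\fc$ is that of $A$ over $S$, where $\bar\fc=\fc/\fc_1$. Their top cohomology modules are $\Omega_A$ and $I/I^2$. Over the smooth variety $U$ they are locally split resolutions of these modules.

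Now take symmetric powers. The top cohomology of $A\ot S^j\fc$ is $\Omega^j_A$, in degree $-j$. That of $A\ot S^l\bar\fc$ is $\Sym^l(I/I^2)$, in degree $-2l$. All the other cohomology modules of these complexes have finite length.

\bigskip

\nt {\bf \S2. The Strategy (and Consequences of Theorem 2):}
The next proposition separates the problem into two independent parts.

\nt {\bf Proposition 2.1:} Theorem 2 holds provided that, for every $j\ge0$:

\medskip

(i) $H^b(\fn,S^j\fc)_q=0$ for $b\ge2$ and $q>b+j$, and

\medskip

(ii) $H^i_\fm(\Omega^j_A)_q=0$ for all $i$ and all $q>2j$.

\medskip

{\bf Proof:} Let ${\cal H}^b(M)_q$ denote the local hypercohomology $\mathbb H^{b-q}_\fm(A\ot M)_q$. Short exact sequences of $\fn$-modules give long exact sequences in $b$. By (2) and (3),
$${\cal H}^b(S^j\fc)_q=\begin{cases}H^b(\fn,S^j\fc)_q&\mbox{if } q>b+j,\\ H_\fm^{b+j-q}(\Omega_A^j)_q&\mbox{if } q\le b+j.\end{cases}$$
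Let $k,t,p$ be as in Theorem 2, and let $0\le l\le k-1$. Put $b=p+t-2l$, so that $b\ge2$. By (3) again,
$${\cal H}^b(S^l\bar\fc)_p=H^t_\fm(\Sym^l(I/I^2))_p.$$
Since $\fc_1$ is a trivial submodule of $\fc$, there is a Koszul resolution of $\fn$-modules
$$0\to\Lambda^l\fc_1\to\cdots\to\fc_1\ot S^{l-1}\fc\to S^l\fc\to S^l\bar\fc\to0.$$
So ${\cal H}^b(S^l\bar\fc)_p$ vanishes if ${\cal H}^{b+a}(S^j\fc)_{p-a}=0$ whenever $a+j=l$. Notice that $(p-a)-(b+a)-j=j-t$. If $j>t$, the group vanishes by (i). If $j\le t$, then $j\le\min(t,k-1)$ and $p\ge k+j$. Hence $p-a=p-l+j>2j$, and the group vanishes by (ii).

The surjection $\Sym^l(I/I^2)\to I^l/I^{l+1}$ has kernel of finite length, so it is surjective on all local cohomology. Thus $H^t_\fm(I^l/I^{l+1})_p=0$ for all $l<k$, and these modules filter $S/I^k$. The last sentence of Theorem 2 follows because $H^t_\fm(S/I^k)_p=H^t(\PP^n,\cI_Y^k(p))$ for $t\ge1$ and $p\ge0$, the case $k=0$ being clear.

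\medskip

Conditions (i) and (ii) are Propositions 3.3 and 4.2. Granting them, we get:

\nt {\bf Corollary 2.2:} Statements (i), (ii) and (iii) of the introduction hold.

\medskip

{\bf Proof:} As $Y$ is smooth, $I^{(k)}/I^k=H^0_\fm(S/I^k)$. This vanishes in degrees $\ge2k$, and $I^k\subset\fm^{2k}$, which proves (i).

Local cohomology of $S/I^k$ occurs only for $t\le\dim Y+1$. If $k\ge2\dim Y+2$, these $t$ satisfy $2k-t\ge k+t$. So $S/I^k$ is $(2k-1)$-regular, which proves (ii).

Let $X$ be the blow-up of $\PP^n$ along $Y$, with hyperplane class $H$ and exceptional divisor $E$. Then $H^i(X,pH-kE)=H^i(\PP^n,\cI_Y^k(p))$ for $k\ge0$. Let $Z$ be the total space of $\cO_X(-H)\oplus\cO_X(E-2H)$. We have
$$H^i(Z,\cO_Z)=\bigoplus_{k\ge0,\ p\ge2k}H^i(\PP^n,\cI_Y^k(p)).$$
This is the Rees algebra for $i=0$, and zero for $i>0$. The map from the smooth variety $Z$ to the spectrum of the Rees algebra is proper, since $H$ and $2H-E$ are base-point-free. It has connected fibers and both sides have dimension $n+2$, so it is birational. This proves (iii).

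\bigskip

\nt {\bf \S3. A Bochner Identity:}
We regard cochains as tensors in $\fc^{\ot h}$, with slots numbered $1,\dots,h$. Subscripts on an operator indicate the slots in which it acts. The transposition $\sigma$ includes the Koszul sign, and is unitary. All formulas below are identities between composites of even maps and permutations, so we may write them as if every element were even.

Let $\delta:\fc\to\fc\ot\fc$ be dual to the bracket, and write $\delta x=x'\ot x''=-x''\ot x'$. Given an inner product on $\fc$, put $\mu=\delta^*$ and $[x,y]=\mu(x\ot y)=-[y,x]$. Define operators on $\fc\ot\fc$ by
$$K(x\ot y)=x'\ot[x'',y],\qquad K^*(x\ot y)=[x,y']\ot y'',$$
$$R=\tfrac12\delta\mu-K-K^*,\qquad R'=\delta\mu+\sigma K^*-K-K^*.$$
Then $K^*=\sigma K\sigma$ is the adjoint of $K$, and $R$ commutes with $\sigma$.

Let $\delta_s$ apply $\delta$ in slot $s$ and move the first output to a new slot $0$. Put $\hat\delta=\sum_s\delta_s$. For $s\ge2$, let $\mu_s$ remove the entry $x$ of slot $1$ and replace the entry $y$ of slot $s$ by $[x,y]$, the remaining slots keeping their numbers. Then $\hat\mu=\sum_{s\ge2}\mu_s$ is the adjoint of $\hat\delta:\fc^{\ot(h-1)}\to\fc^{\ot h}$.

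\nt {\bf Lemma 3.1:} Let $1\le b\le h$, let $\eta\in\fc^{\ot h}$ be skew in its first $b$ slots, and put $\Pi=N_2\cdots N_b$. Then the number
$$B_b(\eta):=\la\Pi^{-1}\hat\mu\Pi\eta,\hat\mu\Pi\eta\ra-\la\Pi\sigma_{01}\hat\delta\eta,\hat\delta\eta\ra$$
is equal to
$$\la\Pi\delta_1\eta,\delta_1\eta\ra+\sum_{s=2}^b\la\Pi R_{1s}\eta,\eta\ra+\sum_{s>b}\la\Pi R'_{1s}\eta,\eta\ra.$$

{\bf Proof:} Let $\pi$ mean $N$ in slots $2,\dots,b$, and the identity in later slots. Then $B_b$ is the quadratic form of
$$\sum_{s,t\ge2}\Pi\mu_t^*\Pi^{-1}\mu_s\Pi-\sum_{s,t\ge1}\delta_s^*\Pi\sigma_{01}\delta_t.$$
A slot other than $1,s,t$ contributes only its factor of $\Pi$, which we suppress. If $s\ne t$ are both at least $2$, the two corresponding terms cancel. Indeed, both send $x\ot y\ot z$, in slots $1,s,t$, to $z'\ot[x,\pi y]\ot\pi z''$. The term $s=t=1$ contributes $\delta_1^*\Pi\delta_1$, because $\sigma_{01}\delta_1=-\delta_1$.

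For each $s\ge2$ four terms remain, indexed by $(s,s)$ twice, $(s,1)$ and $(1,s)$. They send $x\ot y$, in slots $1$ and $s$, to
$$(1\ot\pi)\delta\pi^{-1}[x,\pi y]\;-\;y'\ot[x,\pi y'']\;-\;x'\ot[x'',\pi y]\;-\;[x,y']\ot\pi y''.$$
When $\pi=1$ this is $R'(x\ot y)$.

When $\pi=N$, we need only the quadratic form on skew tensors. It does not change if a term is composed with $-\sigma$ on either side. In this way the second term becomes $-x'\ot[Nx'',y]$, and the fourth becomes $-Nx'\ot[x'',y]$. So the last three terms add up to $-mK$, where $m=N_1+N_s$. The first term gives $\frac m4\delta\mu$, because $\mu N_s=\frac m2\mu$ on skew tensors. On such tensors $K$ and $K^*$ have the same quadratic form. So the total has the form of $\frac m2R$, which is also that of $N_sR$.

\nt {\bf Lemma 3.2:} There is an inner product on $\fc$ for which $R=\Theta$ on $\Lambda^2\fc$. For this inner product, $R'=(1-\sigma)\Theta-\sigma K$ on $\fc\ot\fc$.

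\medskip

{\bf Proof:} Choose an inner product on $\fc_1$. On $\fc_m$ with $m\ge2$, the map $\delta$ is injective and $C>0$. So we may define inductively
$$\la x,y\ra=\tfrac12\la\delta C^{-1}x,\delta y\ra.$$
Then $\mu\delta=2C$ on all of $\fc$.

Give $\Lambda^h\fc$ the inner product $\frac1{h!}\la\ ,\ \ra$. Its differential is $\partial=\frac12\Alt\hat\delta$, where $\Alt=1-\sum_{s=1}^h\sigma_{0s}$. The adjoint differential is $\frac12\hat\mu$. So the Laplacian $\Delta$ satisfies $4\la\Delta\omega,\omega\ra=\|\hat\delta\omega\|^2+hB_1(\omega)$. From $\delta_2^*\delta_1=-K$ and Lemma 3.1 we get
\begin{align*}
\|\hat\delta\omega\|^2&=h\|\delta_1\omega\|^2-h(h-1)\la K_{12}\omega,\omega\ra,\\
B_1(\omega)&=\|\delta_1\omega\|^2+(h-1)\la(\delta\mu-3K)_{12}\omega,\omega\ra.
\end{align*}
Together with $\mu\delta=2C$ and Lemma 1.1(a), these give
$$\la(\Delta-C)\omega,\omega\ra=\binom h2\la(R-\Theta)_{12}\omega,\omega\ra.$$

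Suppose by induction that $R=\Theta$ on $\Lambda^2\fc$ in degrees less than $m$. Then in degree $m$ we have $\Delta=C$ on $\Lambda^1\fc$ and on $\Lambda^3\fc$. Both operators commute with $\partial$ and its adjoint, so they agree on the exact and the coexact parts of $(\Lambda^2\fc)_m$. The harmonic part of $\Lambda^2\fc$ is a copy of $A_2$, on which both vanish. So $\Delta=C$ on $(\Lambda^2\fc)_m$, and $R=\Theta$ there.

It follows that $\delta\mu=(1-\sigma)(K+K^*+\Theta)$, since both sides kill symmetric tensors. Substituting this into $R'$ gives the last assertion.

\nt {\bf Proposition 3.3:} $H^b(\fn,S^j\fc)_q=0$ for $b\ge2$ and $q>b+j$.

\medskip

{\bf Proof:} Use the inner product of Lemma 3.2. A $b$-cochain $\omega$ is a tensor in $\fc^{\ot(b+j)}$ which is skew in the first $b$ slots and symmetric in the others. With $\Alt=1-\sum_{s=1}^b\sigma_{0s}$, its differential is
$$\partial\omega=\Alt\Big(\frac12\sum_{s\le b}\delta_s+\sum_{s>b}\delta_s\Big)\omega.$$
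Write $\omega=N_1\cdots N_b\,\eta$, and put $D\omega=N_1\cdots N_b\,\hat\delta\eta$. In $D$, the operator $\delta_s$ for $s\le b$ has the coefficient $N_s/(N_0+N_s)$ instead of $\frac12$. The resulting difference is symmetric in slots $0$ and $s$, so $\partial\omega=\Alt D\omega$.

Now give the $b$-cochains the weighted inner product
$$(\omega,\omega')=\frac1{b!}\la(N_1\cdots N_b)^{-1}\omega,\omega'\ra.$$
The formula $\partial=\Alt D$ shows that $\partial^*\omega=\hat\mu\Pi\eta$. Since $\Alt^2=(b+1)\Alt$ on tensors skew in slots $1,\dots,b$, it also shows that
$$b!\,(\partial\omega,\partial\omega)=\la(N_0\cdots N_b)^{-1}D\omega,D\omega\ra-b\,\la\Pi\sigma_{01}\hat\delta\eta,\hat\delta\eta\ra.$$
The first term on the right is nonnegative. Therefore
$$(b-1)!\,\big((\partial\omega,\partial\omega)+(\partial^*\omega,\partial^*\omega)\big)\ge B_b(\eta).$$
Both $-\sigma K$ and $\delta_1^*\sigma_{12}\delta_1$ send $x\ot y$ to $[x',y]\ot x''$. So Lemmas 3.1 and 3.2 yield
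\begin{align*}
B_b(\eta)={}&\Big\la\Pi\Big(1+\sum_{s>b}\sigma_{1s}\Big)\delta_1\eta,\delta_1\eta\Big\ra\\
&+\sum_{s=2}^b\la\Pi\Theta_{1s}\eta,\eta\ra+\sum_{s>b}\la\Pi(1-\sigma_{1s})\Theta_{1s}\eta,\eta\ra.
\end{align*}
On $\delta_1\eta$, the operator $1+\sum_{s>b}\sigma_{1s}$ is $j+1$ times the symmetrizer in slots $1,b+1,\dots,b+j$. That is an orthogonal projection commuting with $\Pi$, so the first term is nonnegative. Each of the other terms involves a product of commuting nonnegative operators, by Lemma 1.1(c).

The complex is finite-dimensional in each internal degree, so every class has a harmonic representative $\omega$. For it, all the terms above must vanish. As $b\ge2$, we get
$$\Theta_{12}\eta=0,\qquad(1-\sigma_{1s})\Theta_{1s}\eta=0\quad(s>b).$$
Now $\Theta$ preserves $\fc_m\ot\fc_{m'}$, and is injective on it unless $m=m'=1$. By the first equation and skew symmetry, $\eta$ has degree one in each of the first $b$ slots. By the second, $\Theta_{1s}\eta$ has degree one in slot $s$, and hence so does $\eta$. Thus a nonzero harmonic cochain has $q=b+j$.

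\bigskip

\nt {\bf \S4. Differential Forms on the Cone:}
The sheaf $\Omega_U$ descends to a vector bundle $\cE$ on $Y$, with $H^i(U,\Omega^j_U)_q=H^i(Y,(\wedge^j\cE)(q))$. The bundle $\cE(1)$ is dual to the bundle of affine tangent spaces. For a bundle $\cF$, put $\Gamma(\cF)=\bigoplus_{a\ge0}H^0(Y,\cF(a))$. The following is proved in the appendix.

\nt {\bf Lemma 4A:} (a) The $A$-module $\Gamma(\cE(1))$ is generated in degree $0$, and its relations are generated in degree $1$. Moreover $H^0(\cE(1))=dV\oplus W$, where $W$ is small when placed in degree $1$.

(b) For $j\ge1$ and $a>0$, the bundle $\cE(2)^{\ot j}(a)$ has no higher cohomology, and $\Gamma(\cE(2))^{\ot_Aj}\to\Gamma(\cE(2)^{\ot j})$ is bijective in degree $a$.

\medskip

Put $\widetilde\Omega=\bigoplus_{q\ge1}H^0(\cE(q))$, and let $\tau$ be the kernel of $\Omega_A\to\widetilde\Omega$.

\nt {\bf Proposition 4.1:} The map $\Omega_A\to\widetilde\Omega$ is surjective in degrees $\ge2$, and $\tau$ is concentrated in degree $2$.

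\medskip

{\bf Proof:} Contracting $\alpha\in\widetilde\Omega$ with the vector field $\xi_a$ gives an element $\iota_a\alpha$ of $H^0(U,\cO_U)=A$. For $\omega$ in $\Omega_A$ or in $\widetilde\Omega$, define
$$\alpha*\omega=\sum(\iota_a\alpha)\,\xi^a\omega,$$
which lies in the same module as $\omega$. An element $\alpha$ of $\Omega_A$ acts through its image in $\widetilde\Omega$. The product is equivariant, and it is $A$-bilinear by Lemma 1.1(b). Differentiating the identity in that lemma gives $df*dg=-dg*df$. So $*$ is skew on $\Omega_A$, and by localization it is skew on $\widetilde\Omega$. Note also that $df*\omega$ is the image of $\Theta(f\ot\omega)$ under multiplication.

The module $\tau$ is small. Indeed $(\Omega_A)_q$ is a quotient of $V^{\ot q}$, and its copy $dA_q$ of $A_q$ is not torsion. For $x\in V$ and $\omega\in\tau$ we have $dx*\omega=-\omega*dx=0$. Since $\Theta$ is invertible on $V\ot\tau$, we conclude that $\fm\tau=0$.

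Likewise $\Theta$ is invertible on $A_+\ot W$. So we can define an equivariant map $\ell:A_+\ot W\to\Omega_A$ by
$$\ell\,\Theta(f\ot\alpha)=-\alpha*df.$$
In $\widetilde\Omega$ the right side equals $df*\alpha$. Hence $\ell(f\ot\alpha)$ is a lift of $f\alpha$.

We claim that $\ell$ is $A$-linear. On $A_+\ot A_+\ot W$, consider
$$\Psi(g\ot f\ot\alpha)=g\,\ell(f\ot\alpha),\qquad\Psi'(g\ot f\ot\alpha)=\ell(gf\ot\alpha).$$
The map $\Psi\Theta_{23}$ sends $g\ot f\ot\alpha$ to $-g\,\alpha*df$. The map $\Psi(\Theta_{12}+\Theta_{13})$ sends it to $dg*\ell(f\ot\alpha)=-f\alpha*dg$. On the other hand $\Psi'\Theta_{12}=0$, while $\Psi'(\Theta_{13}+\Theta_{23})$ sends it to $-\alpha*d(gf)$. So $\Psi$ and $\Psi'$ agree after composition with $\Theta_{12}+\Theta_{13}+\Theta_{23}$. This operator is positive definite, which proves the claim.

Extend $\ell$ to $A_+\ot\widetilde\Omega_1$ by $\ell(f\ot dx)=f\,dx$. We get an $A$-linear surjection onto $(\Omega_A)_{\ge2}$ which lifts the multiplication map to $\widetilde\Omega_{\ge2}$. By Lemma 4A(a), that multiplication map is surjective and its kernel is generated in degree $2$. The image of this kernel under $\ell$ is $\tau$, as $\tau_1=0$. So $\tau$ is generated in degree $2$, and we have seen that $\fm\tau=0$.

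\nt {\bf Proposition 4.2:} $H^i_\fm(\Omega_A^j)_q=0$ for all $i$ and all $q>2j$.

\medskip

{\bf Proof:} For $j=0$ this is the Borel--Weil theorem. For $j\ge1$, put $M=(\Omega_A)_{\ge2}$ and consider
$$M^{\ot_Aj}\longrightarrow\Omega_A^{\ot_Aj}\longrightarrow H^0(U,\Omega_U^{\ot j}).$$
The first map is surjective in degrees $\ge2j$, because $\Omega_A$ is generated in degree $1$. By Proposition 4.1, $M^{\ot j}$ maps onto $(\widetilde\Omega_{\ge2})^{\ot j}$. The kernel is spanned by tensors with a factor in $\tau$, so it is concentrated in degree $2j$. By Lemma 4A(b), the displayed composite is therefore bijective in degrees $q>2j$. Hence so is the second map.

Taking skew parts gives the vanishing for $i=0,1$. For $i\ge2$ the group is $H^{i-1}(Y,(\wedge^j\cE)(q))$, which vanishes by Lemma 4A(b).

\medskip

This completes the proof of Theorem 2.

\bigskip

\nt {\bf \S5. The Value of $e_Y$:}
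We keep the notation $X,H,E$ of \S2. Let $\phi$ be the morphism given by $|2H-E|$.

\nt {\bf Proposition 5.1:} $e_Y\ge1-\df(Y)$.

\medskip

{\bf Proof:} Let $y,z\in V_\lambda$ be highest and lowest weight vectors. They give a point of the dense orbit in $Y\times Y$. So the line joining them is not contained in $Y$, and $x=y+z$ defines a point outside $Y$. By Terracini's lemma, the affine tangent spaces satisfy $\dim(T_y\cap T_z)=\df(Y)$.

The map $\phi$ sends a vector to its square in $\Sym^2V_\lambda/V_{2\lambda}$. So $u\in V_\lambda$ represents a vector in the kernel of $d\phi_x$ exactly when $xu\in V_{2\lambda}+\CC yz$. This holds for $u=y$ and $u=z$. Suppose it holds for a vector $u$ with no component of highest or lowest weight. The weights of $yu$ lie strictly above that of $yz$, and those of $zu$ lie strictly below it. So $yu$ and $zu$ both lie in $V_{2\lambda}=I_2^\perp$, which says that $u\in T_y\cap T_z$. Thus the kernel of $d\phi_x$ has dimension at most $m:=\df(Y)+1$. Note that $m\le\dim Y+1\le n$.

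Let $X'\subset X$ be the complete intersection of $m$ general members of $|H|$ through $x$. Then $x$ is isolated in its fiber of $\phi|_{X'}$. By Stein factorization and Serre's theorem, $\cO_{X'}(k(2H-E)-H)$ has a section which is nonzero at $x$ when $k\gg0$.

If $e_Y\le-\df(Y)$, then $H^i(X,(2k-1-i)H-kE)=0$ for $1\le i\le m$. By the Koszul complex of $X'$, our section extends to $X$. But a form of degree $2k-1$ with multiplicity $k$ at $y$ and at $z$ vanishes on the line joining them. This is a contradiction.

\nt {\bf Corollary 5.2:} $e_Y=1-\df(Y)$, unless $Y$ is an adjoint variety of type $B,D,E,F$ or $G$, in which case $e_Y\in\{0,1\}$.

\medskip

{\bf Proof:} By Theorem 2 and Proposition 5.1, we need only an upper bound when $\df(Y)>0$. The flag varieties of positive defect are classified (\cite{Z}, Chapter III; \cite{Ka}), and they are as follows.

\medskip

(a) The three families of Theorem 1, of defects $2$, $1$ and $4$. That theorem gives the bound.

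(b) Quadrics, of defect $n-1$, and the spinor tenfold in $\PP^{15}$, of defect $6$. Here $1-\df(Y)=2r-n$, so \cite{BEL} applies.

(c) The Cayley plane in $\PP^{26}$, with $r=10$ and defect $8$. By \cite{Be}, Proposition 2.1, we have $e_Y\le e$ if $X$ carries an effective log canonical divisor of class $(e+n)H-rE$. The strict transform of the secant cubic is smooth, of class $3H-2E$ (\cite{ES}). Adding eight general members of $|2H-E|$ gives $e_Y\le-7$.

(d) General hyperplane sections of $\PP^l\times\PP^l$, of $G(2,2l)$ and of the Cayley plane, of defects $1$, $3$ and $7$. The restriction sequence shows that a transverse hyperplane section raises $e_Y$ by at most one.

(e) Adjoint varieties, of defect $1$. Those of types $A$ and $C$ already occur in (d) and (a).

\bigskip

\nt {\bf Appendix. Filtrations of the affine tangent space.}
We prove Lemma 4A by filtering $\cE(1)$ and $\cE(2)$ with bundles attached to Schubert varieties. We need two standard consequences of Frobenius splitting (see \cite{BK}, Theorems 1.2.8 and 2.3.10, \S1.6 and Chapter 3).

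\medskip

(F1) Let $Y_1,\dots,Y_h$ be flag varieties of $G$. For each $s<h$, let $Z_s\subset\prod Y_i$ be the preimage of a nonempty closed $G$-stable subset of $Y_s\times Y_{s+1}$. Any subscheme $Z$ built from the $Z_s$ by unions and intersections is reduced, and $H^i(\cI_Z\ot{\cal L})=0$ for $i>0$ and ${\cal L}$ ample.

\medskip

(F2) Let $\Sigma$ be a nonempty union of Schubert varieties in a flag variety, on which ${\cal L}$ is an ample or trivial line bundle. Then every section of ${\cal L}|_\Sigma$ extends, and $H^i(\Sigma,{\cal L})=0$ for $i>0$.

\nt {\bf Definition:} A {\bf Schubert module} is a nonzero $P$-submodule $D$ of some $V_\nu$ that is generated by extremal weight vectors. The corresponding {\bf Schubert bundle} is $G\times^PD^*$.

\nt {\bf Lemma A1:} Let $\cF,\cF'$ be Schubert bundles, coming from $V_\nu$ and $V_{\nu'}$.

(a) $H^0(\cF)=V_\nu^*$, and $\cF(a)$ has no higher cohomology for $a\ge0$.

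(b) $\Gamma(\cF)$ is generated in degree $0$, with relations generated in degree $1$.

(c) $\Gamma(\cF)\ot_A\Gamma(\cF')\to\Gamma(\cF\ot\cF')$ is bijective in positive degrees.

\medskip

{\bf Proof:} Let $Y_\nu$ be the orbit of the highest weight line in $V_\nu$. The module $D$ is the span of a closed $P$-stable subset $\Sigma\subset Y_\nu$. By (F2), $\cF$ is the derived direct image on $Y$ of $\cO_{Y_\nu}(1)$ from $Z=G\times^P\Sigma\subset Y_\nu\times Y$. For $a>0$, part (a) follows from (F1). For $a=0$, project $Z$ to $Y_\nu$ and apply (F2) to the fibers.

For the rest we follow the method of \cite{IM} and \cite{Bz}. In $Y_\nu\times Y^a\times Y_{\nu'}$, with $a\ge1$, impose $Z$ on the first two factors, $Z'$ on the last two, and the diagonal on all other adjacent pairs. The intersection is $Z\times_YZ'$. By (F1) and the Mayer--Vietoris sequences of ideal sheaves, the map
$$V_\nu^*\ot V^{\ot a}\ot V_{\nu'}^*\to H^0(\cF\ot\cF'(a))$$
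is onto, and its kernel is spanned by the relations between adjacent factors. Taking $\cF'=\cO_Y$ gives (b), and the general case then gives (c).

\medskip

The bundle $\cE(1)$ is $G\times^PT^*$, where $T=\mathfrak gv$. Call a simple root $\alpha$ {\bf marked} if $\lambda_\alpha:=\la\lambda,\alpha^\vee\ra>0$. The {\bf shape} of a positive root is the part of its expansion that involves marked roots. Write $e_\beta,f_\beta$ for root vectors of weights $\pm\beta$. Then $T=\bigoplus T_\gamma$, where $T_0=\CC v$ and, for $\gamma\ne0$, the space $T_\gamma$ is spanned by the $f_\beta v$ with $\beta$ of shape $\gamma$.

By \cite{ABS}, $T_\gamma$ is irreducible under the Levi subgroup $L\subset P$. Its highest weight is $\lambda-\beta_\gamma$, where $\beta_\gamma$ is the lowest root of shape $\gamma$. Also, roots of the same nonzero shape and the same length are conjugate under the Weyl group of $L$. The nilradical of $\mathfrak p$ is generated by the spaces $\mathfrak u_\alpha$ spanned by root vectors of shape $\alpha$, for $\alpha$ marked, and $\mathfrak u_\alpha T_\gamma\subset T_{\gamma-\alpha}$. Call $\gamma$ {\bf bad} if $\lambda-\beta_\gamma$ is not dominant, and {\bf good} otherwise.

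\nt {\bf Lemma A2:} $T$ has a filtration by Schubert modules. The first has $\nu=\lambda$, and the others have $|\nu|<|\lambda|$.

\medskip

{\bf Proof:} Suppose first that $Y$ has no factor $G_2/B$. If $\gamma$ is bad and $\beta=\beta_\gamma$, choose a marked $\alpha$ with $\lambda_\alpha=1$ and $\la\beta,\alpha^\vee\ra=2$. Either $\beta=\alpha$, or $\alpha$ is short and $\beta$ is long in a factor of type $B$, $C$ or $F$. In these types, a long root has an even coefficient at every short simple root.

If $\gamma$ is $\alpha$ or $2\alpha$, then $\la\lambda,\beta^\vee\ra=1$, so $f_\beta v$ is extremal in $V_\lambda$. We attach such $\gamma$ to the shape $0$. These $T_\gamma$ and $T_0$ together form a Schubert module $D_0\subset V_\lambda$.

We attach any other bad $\gamma$ to $\gamma'=\gamma-\alpha$, the shape of the root $\beta-\alpha$. Its coefficient at $\alpha$ is odd and $\gamma'\ne\alpha$. So the roots of shape $\gamma'$ are short and not simple, and $\nu=\lambda-\beta_{\gamma'}$ is dominant. The weight $\lambda-\beta=s_\alpha(\lambda-\beta+\alpha)$ is conjugate to $\nu$. The extremal vector of this weight generates a $P$-submodule of $V_\nu$ which is isomorphic to $T_{\gamma'}\oplus T_\gamma$ under $L$. There, as in $T$, the map $\mathfrak u_\alpha\ot T_\gamma\to T_{\gamma'}$ is nonzero. Such an $L$-map is unique up to a scalar, since the weights of $\mathfrak u_\alpha$ have multiplicity one.

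Give a good shape $\gamma'$, and all shapes attached to it, the level $(\lambda,\gamma')$. We claim that every nonzero map $\mathfrak u_{\alpha'}\ot T_\gamma\to T_{\gamma-\alpha'}$ lowers the level, unless $\gamma$ is bad and $\alpha'=\alpha$. This is clear when $\gamma$ is good or attached to $0$. In the remaining case it suffices to show that $\alpha'$ is long, for then $(\lambda,\alpha')>(\lambda,\alpha)$.

As $f_\beta v$ generates $T_\gamma$, there is a root $\epsilon$ of shape $\alpha'$ such that $\beta-\epsilon$ is a root. If $\alpha'\ne\alpha$ is short, then so is $\epsilon$. Normalizing $|\alpha|=1$, we have $(\beta,\alpha)=(\beta,\epsilon)=1$. Also $(\alpha,\epsilon)\le0$, since $\alpha-\epsilon$ is not a root. Then $|\beta-\alpha-\epsilon|^2\le0$. So the long root $\beta=\alpha+\epsilon$ has an odd coefficient at $\alpha$, which is impossible. This proves the claim.

The level therefore filters $T$ by $P$-submodules. Each quotient is a direct sum, over good $\gamma'$, of modules consisting of $T_{\gamma'}$ and the $T_\gamma$ attached to it. By the uniqueness noted above, these are Schubert modules.

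Finally consider a factor $G_2/B$, with short simple root $\alpha$ and long simple root $\alpha'$. Its bad simple roots go into $D_0$ as before. Since $T/D_0$ is a direct sum over the simple factors of $G$, we can treat the rest of this factor separately. Its only other possible bad root is $\alpha'+3\alpha$, when $\lambda_\alpha\le2$. In that case, filter by height and group together the roots $\alpha'+i\alpha$ with $\lambda_\alpha\le i\le3$. They give a full $\alpha$-string running from a dominant weight $\nu$ to $s_\alpha\nu$, which is a Schubert module.

Apart from $D_0$, each $\nu$ that occurs is a dominant weight of $V_\lambda$ other than $\lambda$. So it is shorter than $\lambda$.

\nt {\bf Proof of Lemma 4A:} By Lemma A1(a), the functor $\Gamma$ is exact on the filtration of $\cE(1)$ given by Lemma A2. So part (a) follows from Lemma A1(a) and (b).

For (b), call a bundle on a simple factor of $Y$ {\bf elementary} if it is homogeneous, irreducible and globally generated. On $G_2/B$ we also admit pull-backs of such bundles under the $\PP^1$-fibration $\pi$ of the short simple root. An elementary bundle on $Y$ is an external tensor product of these, and is a Schubert bundle. Let ${\cal D}$ be the class of bundles filtered by elementary ones.

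The bundle $\cE(2)$ lies in ${\cal D}$. Indeed $2\lambda-\beta_\gamma$ is dominant, except for the root $\alpha'+3\alpha$ of a factor $G_2/B$ with $\lambda_\alpha=1$. That root forms a full $\alpha$-string with $\alpha'+2\alpha$.

We claim that if $\cF$ and $\cF'$ are elementary, then $\cF\ot\cF'\in{\cal D}$ and the map $H^0(\cF)\ot H^0(\cF')\to H^0(\cF\ot\cF')$ is onto. This can be checked on each simple factor. If both bundles are irreducible, their product is globally generated and completely reducible. By Borel--Weil, no proper $G$-submodule of its sections generates it, and the claim follows. In the other cases on $G_2/B$, surjectivity follows in the same way after applying $\pi_*$. A product of two pull-backs is a sum of elementary pull-backs. The product of a pull-back and a line bundle corresponds to a single $\alpha$-string. It is filtered by dominant characters and at most one full string, so it too lies in ${\cal D}$.

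Thus ${\cal D}$ is closed under tensor products, and Lemma A1(a) gives the vanishing in (b). For $\cF,\cF'\in{\cal D}$, the map
$$\Gamma(\cF)\ot_A\Gamma(\cF')\to\Gamma(\cF\ot\cF')$$
is surjective, with kernel concentrated in degree $0$. For elementary bundles this is the claim together with Lemma A1(c). The general case follows by the snake lemma, since the source is right exact and the target is exact in each variable. A module concentrated in degree $0$ remains so after tensoring with $\Gamma(\cE(2))$, which is generated in degree $0$. Induction on $j$ now proves (b).

\end{document}
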